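\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\CP}{\mathbb{C}P^{\infty}}
\newcommand{\BPn}[1][n]{BP\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\ctensor}{\mathbin{\widehat{\otimes}}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Finite generation in complex cobordism]
{Finite generation in the complex cobordism\\ of classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
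We prove that the Brown--Peterson cohomology of the classifying space of a
compact Lie group $G$ is finitely generated, and indeed has a finite free
resolution, over the ring of power series in the Chern classes of a faithful
representation. For finite $G$, finite generation holds integrally in complex
cobordism. This is the cobordism analogue of the theorem of Evens and Venkov.
The proof shows that the tower of truncated theories $\BPn^*(BG)$ stabilises
at a finite height. It sets an unstable lower bound for the degrees of the
obstructions against an upper bound derived from Quillen's stratification by
elementary abelian subgroups.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
This paper answers the question of whether the complex cobordism of a
classifying space $BG$ is finitely generated: integrally when $G$ is a finite
group, and at each prime when $G$ is any compact Lie group. We combine
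Wilson's splitting theorem \cite{Wilson} with the local
cohomology methods of Greenlees \cite{Greenlees}.

\medskip
Recall that Evens \cite{Evens} and Venkov \cite{Venkov} proved the ordinary
cohomology ring of a finite group to be finitely generated. Venkov's argument
applies to any compact Lie group, and shows that $H^*(BG)$ is a finite module
over the Chern classes of a faithful representation. It extends to complex
oriented theories whose coefficients are Noetherian; see, for example,
\cite{GS}. It does not extend to complex cobordism $MU$, or to its $p$-local
summand $BP$ with coefficients $\Z_{(p)}[v_1,v_2,\ldots]$. For a finite complex
one may use coherence of the coefficient ring instead \cite{Smith}, since any
finite presentation involves only finitely many of the $v_i$. This too breaks
down for $BG$: already for the cyclic group of order $p$ the defining relation
$[p](t)=0$ involves all of them.

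Finite generation has therefore been known through calculation, as in the work
of Landweber \cite{Landweber} on abelian groups, of Wilson \cite{WilsonBO} on
orthogonal groups and of Kono and Yagita \cite{KY} on various other Lie groups.
There is a general structure theory for $BP^*(BG)$ when the Morava
$K$-theories of $BG$ lie in even degrees, due to Ravenel, Wilson and Yagita
\cite{RWY} and continued by Barthel and Stapleton \cite{BS}, but the examples
of Kriz and Lee \cite{KL} show that this hypothesis can fail. We know of no
earlier proof of finite generation in general, even for finite $p$-groups. The
question gains interest from Totaro's factorisation \cite{TotaroChow} of the
cycle map from the Chow ring of $BG$ through $MU^*(BG)\ctensor_{MU^*}\Z$, the
quotient of $MU^*(BG)$ by the closure of the ideal generated by $MU^{<0}$.
Finiteness questions for the Chow ring are raised in
\cite[Chapter 18]{TotaroBook}, and over suitable fields that ring is not
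Noetherian \cite{TotaroMotive}.

\medskip
Our unstable point of view is in the spirit of Green, Hunton and Schuster
\cite{GHS}. There a generalised cohomology
class on $BG$ is treated as an unstable map into a space of the representing
$\Omega$-spectrum, and the information so obtained is organised by Quillen's
stratification \cite{Quillen}. The outcome is a tower of varieties, indexed by
chromatic height, which becomes constant at the $p$-rank of $G$. We study
the tower of truncated theories $\BPn$, and obtain a
stabilisation of the cohomology modules themselves. Writing $X_{hG}$ for the
Borel construction $EG\times_GX$, we deduce

\begin{thm}\label{theorem:main}
Let $p$ be a prime, $G$ a closed subgroup of the unitary group $U(N)$ and $X$ a
finite $G$-CW complex. Then $BP^*(X_{hG})$ has a finite resolution by finitely
generated free modules over
$$BP^*(BU(N))=BP^*\pow{c_1,\ldots,c_N}\,.$$
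In particular, $BP^*(BG)$ is a finitely generated and finitely presented module
over this ring.
\end{thm}

The stabilisation itself, and the other forms of finite generation, are
collected in the next result.

\begin{thm}\label{theorem:basics}
Let $p$, $G$ and $X$ be as in Theorem~\ref{theorem:main}.
\begin{enumerate}
\item There is an integer $m\geqslant0$ such that
$BP^*(X_{hG})\to\BPn^*(X_{hG})$ is surjective for all $n\geqslant m-1$. For
$n\geqslant m$, multiplication by $v_n$ is injective on $BP^*(X_{hG})$.

\item $MU_{(p)}^*(X_{hG})$ is a finitely generated module over
$MU_{(p)}^*\pow{c_1,\ldots,c_N}$.

\item If $G$ is finite, then $MU^*(BG)$ is a finitely generated module over
$MU^*\pow{c_1,\ldots,c_N}$.

\item $BP^*(BG)\ctensor_{BP^*}\Z_{(p)}$ is a finitely generated
$\Z_{(p)}$-algebra. If $G$ is finite, then $MU^*(BG)\ctensor_{MU^*}\Z$ is a
finitely generated ring.

\item If $G$ is finite and $X$ is a point, then the least $m$ in {\em (1)} is
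at least the $p$-rank of $G$. Equality holds if the Sylow $p$-subgroups of $G$
are abelian.
\end{enumerate}
\end{thm}

The obstruction to lifting classes from $\BPn[n-1]$ to $\BPn$ is the kernel of
$v_n$ on $\BPn$-cohomology. For any space, Wilson's theorem confines this
kernel to degrees greater than $2p^n$. We show that for a Borel construction it
is confined, once $n$ is large, to degrees below a bound independent of $n$. So
it vanishes. When the group is trivial the second bound is just the dimension
of $X$, and the argument is that of Johnson and Wilson \cite{JW}. The use of
local cohomology to bound degrees is modelled on the work of Benson
\cite{Benson} and Symonds \cite{Symonds} on regularity in ordinary group
cohomology. Unlike Symonds, we do not obtain explicit bounds for the degrees of
the generators.

\medskip
Section~\ref{section:tower} introduces the height of a space and records the
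unstable bound. In section~\ref{section:subgroups} we study torus actions,
comparing a Borel construction with those obtained from fixed points and from
quotient tori. Section~\ref{section:finite} contains the uniform upper bound
and the proof that the height is finite. We pass from the tower to $BP$ and
$MU$ in section~\ref{section:limit}, and section~\ref{section:examples} gives
the comparison with the $p$-rank and some examples.

\section{The truncation tower}
\label{section:tower}
The purpose of this section is to define the invariant whose finiteness we
shall prove, and to assemble the standard facts we need about it.

Fix a prime $p$. Spaces are CW complexes and cohomology is unreduced. Rings,
ideals and modules are graded, by cohomological degree, and power series are
understood in the graded sense: if $t$ has degree $2$, then the degree $k$ part
of $L\pow{t}$ is $\prod_iL^{k-2i}t^i$. Thus $L\mapsto L\pow{t}$ is an exact
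functor. A module is \emph{bounded above} if it vanishes in all sufficiently
large degrees.

We abbreviate $\BPn$ to $P_n$, so that $P_n^*=\Z_{(p)}[v_1,\ldots,v_n]$ with
$v_i$ in degree $-2(p^i-1)$. As usual $v_0=p$ and $P_{-1}=H\F$. We take $BP$
and the $P_n$ to be the standard quotients of $MU_{(p)}$ by regular sequences,
formed in the category of $MU$-modules \cite[Chapter V]{EKMM}. Then $P_n^*(Y)$
is a module over $MU_{(p)}^*(Y)$, and Gysin sequences and the projective bundle
theorem are available. Each $P_n$ has a unital product over $MU$
\cite{Strickland}. We use this only to see that an element of $MU_{(p)}^*(Y)$
whose image in $P_n^*(Y)$ is zero acts as zero. The formal group law $F$
satisfies
\begin{equation}\label{pseries}
[p](t)\equiv v_it^{p^i}\mod(v_0,\ldots,v_{i-1},t^{p^i+1})\,.
\end{equation}

\begin{defn}\label{def:height}
For a space $Y$ and $n\geqslant0$, let $K_n(Y)$ be the kernel of multiplication
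by $v_n$ on $P_n^*(Y)$. The \emph{height} $h(Y)$ is the least $m\geqslant0$
such that $K_n(Y)=0$ for all $n\geqslant m$, or $\infty$ if there is no such
$m$.
\end{defn}

The cofibre of $v_n$ on $P_n$ is $P_{n-1}$, so there is an exact sequence of
$MU_{(p)}^*(Y)$-modules
\begin{equation}\label{bockstein}
0\to K_n(Y)\to P_n^*(Y)\xrightarrow{v_n}P_n^*(Y)\to P_{n-1}^*(Y)
\xrightarrow{\delta}K_n(Y)\to0
\end{equation}
in which $\delta$ raises degree by $2p^n-1$. In particular, $K_n(Y)=0$ if and
only if $P_n^*(Y)\to P_{n-1}^*(Y)$ is surjective.

The unstable input is the following property of the spaces $\mathbf{BP}_k$ and
$\mathbf{BP\langle n\rangle}_k$ in the $\Omega$-spectra for $BP$ and $P_n$.

\begin{thm}[Wilson \cite{Wilson}; see also \cite{BW}]\label{theorem:wilson}
For $n\geqslant0$ and $k\leqslant2(p^n+\cdots+p+1)$, the map
$\mathbf{BP}_k\to\mathbf{BP\langle n\rangle}_k$ has a section up to homotopy.
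Hence $BP^k(Y)\to P_n^k(Y)$ is surjective for every space $Y$. \qed
\end{thm}

\begin{cor}\label{cor:lower}
For every space $Y$ and every $n\geqslant1$, the module $K_n(Y)$ vanishes in
degrees $j\leqslant2p^n$.
\end{cor}

\begin{proof}
By \eqref{bockstein}, the degree $j$ part of $K_n(Y)$ is the cokernel of
$P_n^k(Y)\to P_{n-1}^k(Y)$, where $k=j-2p^n+1\leqslant1$. This map is surjective
because $BP^k(Y)\to P_{n-1}^k(Y)$ is.
\end{proof}

\begin{remark}
It matters here that $Y$ is a space. For the connective spectrum $P_{n-1}$ the
module $K_n$ is non-zero in arbitrarily negative degrees when $n\geqslant2$.
\end{remark}

Now let $T$ be a torus of rank $N$. Put
$$A_n=P_n^*(BT)=P_n^*\pow{t_1,\ldots,t_N}\,,\qquad I=(t_1,\ldots,t_N)\,,$$
where the $t_i$ are the Euler classes of a basis of characters. This is a
commutative ring, being a quotient of $MU_{(p)}^*(BT)$. It is Noetherian, since
it is $I$-adically complete in each degree and its associated graded ring is
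$P_n^*[t_1,\ldots,t_N]$. Every homogeneous element outside the ideal
$(v_0,\ldots,v_n)+I$ is a unit, so $A_n$ is local in the graded sense and
Nakayama's lemma holds for its finitely generated modules; see
\cite[\S1.5]{BH}. The same remarks apply to
$$R_n=P_n^*(BU(N))=P_n^*\pow{c_1,\ldots,c_N}\,.$$

\begin{lemma}\label{lemma:noeth}
If $X$ is a finite $T$-CW complex, then $P_n^*(X_{hT})$ is a finitely generated
$A_n$-module.
\end{lemma}

\begin{proof}
As $A_n$ is Noetherian, induction on the cells reduces us to an orbit $X=T/H$.
This is a product of circles on which $T$ acts by characters, so $X_{hT}$ is an
iterated circle bundle over $BT$. Now apply the Gysin sequences.
\end{proof}

\section{Reduction by cyclic subgroups}
\label{section:subgroups}
Throughout this section $T$ is a torus of rank $N$ and $X$ is a finite $T$-CW
complex. We prove two results, which between them provide the inductive step of
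the next section. The first allows us to divide out the kernel of the action.

\begin{prop}\label{prop:kernel}
Suppose a finite cyclic subgroup $C$ of $T$ acts trivially on $X$, and put
$\bar T=T/C$. Then $h(X_{hT})\leqslant h(X_{h\bar T})+1$.
\end{prop}

We need an algebraic lemma. Write $\bar A_n=P_n^*(B\bar T)$.

\begin{lemma}\label{lemma:regular}
Let $L$ be a finitely generated $\bar A_n$-module on which $v_n$ acts
injectively. Let $s\in\bar A_n$ be the Euler class of a character, and let
$q\geqslant1$. Then $f=[q](t)-_Fs$ acts injectively on $L\pow{t}$.
\end{lemma}

\begin{proof}
The module $L$ embeds in $v_n^{-1}L$. The latter has a finite filtration whose
quotients are, up to shifts of degree, integral domains $D$ which are quotient
rings of $v_n^{-1}\bar A_n$. Each $D\pow{t}$ is again a domain, so it is enough
to show that $f$ is non-zero in $D\pow{t}$.

Suppose that it is zero. Its constant term is a unit multiple of $s$, so $s=0$
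in $D$, and hence $[q](t)=0$ in $D\pow{t}$. On the other hand $v_n\ne0$ in $D$,
so $[p](t)\ne0$ by \eqref{pseries}, applied to the least $i$ for which
$v_i\ne0$. For a prime $\ell\ne p$, the series $[\ell](t)$ has a unit as its
linear coefficient. Over a domain, a composite of non-zero power series without
constant term is non-zero. Thus $[q](t)\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Let $q$ be the order of $C$, and choose a character $\chi$ of $T$ which is
injective on $C$. Then $\chi^q$ descends to a character $\bar\chi$ of $\bar T$;
call its Euler class $s$. The map $g\mapsto(gC,\chi(g))$ identifies $T$ with
the kernel of the surjective character
$$\bar T\times S^1\lra S^1\,,\qquad(y,z)\mapsto z^q\,\bar\chi(y)^{-1}\,.$$
So $X_{hT}$ is a circle bundle over $X_{h\bar T}\times\CP$, with Euler class
$f=[q](t)-_Fs$.

We may assume that $m=h(X_{h\bar T})$ is finite. Let $n\geqslant m$. By
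Lemmas~\ref{lemma:noeth} and~\ref{lemma:regular}, $f$ acts injectively on
$$P_n^*(X_{h\bar T}\times\CP)=P_n^*(X_{h\bar T})\pow{t}\,.$$
The Gysin sequence then gives
\begin{equation}\label{gysin}
P_n^*(X_{hT})\cong P_n^*(X_{h\bar T})\pow{t}/f\,.
\end{equation}
Since $K_{n+1}(X_{h\bar T})=0$, the map
$P_{n+1}^*(X_{h\bar T})\to P_n^*(X_{h\bar T})$ is surjective. By \eqref{gysin}
so is $P_{n+1}^*(X_{hT})\to P_n^*(X_{hT})$. Therefore $K_{n+1}(X_{hT})=0$ for
all $n\geqslant m$.
\end{proof}

The second result is a form of localisation in the manner of \cite{Quillen}.
Note that, $T$ being abelian, the fixed point set $X^C$ of any subgroup $C$ is
a $T$-subcomplex of $X$.

\begin{prop}\label{prop:localise}
Fix $n\geqslant0$, and suppose that $K_n((X^C)_{hT})=0$ for every subgroup $C$
of $T$ of order $p$. Then $K_n(X_{hT})$ is bounded above.
\end{prop}

\begin{proof}
Write $K=K_n(X_{hT})$, a finitely generated $A_n$-module, and write $e(\chi)$
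for the Euler class of a character $\chi$.

Fix $C$ of order $p$. Each cell of $X$ outside $X^C$ has an isotropy group $H$
which does not contain $C$. There is then a character $\chi$ which is trivial
on $H$ but not on $C$, and $e(\chi)$ annihilates $P_n^*(BH)$. Hence the
relative group $P_n^*(X_{hT},(X^C)_{hT})$ is annihilated by a product $e_C$ of
Euler classes of characters which are non-trivial on $C$. By hypothesis every
element of $K$ restricts to zero on $(X^C)_{hT}$, and so comes from the
relative group. Thus $e_CK=0$.

Let $\m=(v_0,\ldots,v_n)$, so that $A_n/\m A_n=\F[t_1,\ldots,t_N]$. Let $k$ be
an algebraic closure of $\F$, and let $W$ be the subgroup of elements of order
dividing $p$ in $T$. We regard $\F[t_1,\ldots,t_N]$ as a ring of polynomial
functions on $W\otimes k$; the image of $e(\chi)$ is the linear form determined
by the restriction of $\chi$ to $W$.

We claim that the images of the $e_C$ have no common zero other than the
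origin. Given a non-zero $a\in W\otimes k$, let $V$ be the smallest subgroup of
$W$ with $a\in V\otimes k$. A linear form defined over $\F$ vanishes at $a$
only if it vanishes on $V$. So if $C$ is a subgroup of $V$ of order $p$, then
no factor of $e_C$ vanishes at $a$. This proves the claim.

By the Nullstellensatz the $e_C$ generate an ideal of finite codimension in
$\F[t_1,\ldots,t_N]$. Hence $K/\m K$ is finite dimensional, and vanishes in
degrees greater than some $b$. Let $K'$ be the submodule of $K$ generated by
the elements of degree greater than $b$. Any such element has the form
$\sum v_iy_i$ with $y_i\in K$. As the $v_i$ have non-positive degree, the $y_i$
also have degree greater than $b$. Thus $K'=\m K'$, and $K'=0$ by Nakayama's
lemma.
\end{proof}

\section{Finiteness of the height}
\label{section:finite}
In this section we prove the central result of the paper.

\begin{thm}\label{theorem:height}
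If $G$ is a compact Lie group and $X$ is a finite $G$-CW complex, then
$h(X_{hG})$ is finite.
\end{thm}

Proposition~\ref{prop:localise} bounds the degrees of $K_n$ for each $n$
separately. To bring Corollary~\ref{cor:lower} to bear we must make the bound
independent of $n$, and this is the content of the following result. Until the
proof of Theorem~\ref{theorem:height} we retain the torus $T$ and the finite
$T$-CW complex $X$ of the previous section, and write
$$M_n=P_n^*(X_{hT})\,,\qquad K_n=K_n(X_{hT})\,.$$

\begin{prop}\label{prop:uniform}
Suppose that $K_n$ is bounded above for each $n\geqslant m$. Then there is a
single integer $b'$ such that $K_n$ vanishes in degrees greater than $b'$ for
all $n\geqslant m$.
\end{prop}

We use the local cohomology $H^s_I(L)$ of an $A_n$-module $L$. This is computed
by the stable Koszul complex on $t_1,\ldots,t_N$, so it is the same whether an
$A_{n-1}$-module is considered over $A_{n-1}$ or over $A_n$. It vanishes for
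$s>N$, and $H^0_I(L)$ is the submodule of elements killed by a power of $I$. If
$L$ is bounded above, then $H^0_I(L)=L$ and $H^s_I(L)=0$ for $s\geqslant1$.

\begin{lemma}\label{lemma:serre}
If $L$ is a finitely generated $A_n$-module, then each $H^s_I(L)$ is bounded
above.
\end{lemma}

\begin{proof}
The module $H^s_I(A_n)$ is zero for $s\ne N$, while $H^N_I(A_n)$ is free over
$P_n^*$ on the monomials $t_1^{-a_1}\cdots t_N^{-a_N}$ with all
$a_i\geqslant1$. So the lemma holds for free modules. In general, choose an
exact sequence $0\to L'\to L''\to L\to0$ of finitely generated modules with
$L''$ free. The exact sequence $H^s_I(L'')\to H^s_I(L)\to H^{s+1}_I(L')$ gives
the result by descending induction on $s$.
\end{proof}

The next lemma uses the topology to control $H^0_I$ by the higher local
cohomology. Let $d$ be the dimension of the underlying space of $X$.

\begin{lemma}\label{lemma:ss}
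Suppose that $H^s_I(M_n)$ vanishes in degrees greater than $b$ for all
$s\geqslant2$. Then $H^0_I(M_n)$ vanishes in degrees greater than
$\max(d,b+N)$.
\end{lemma}

\begin{proof}
The function spectrum $\cA=F(BT_+,MU_{(p)})$ is a commutative $S$-algebra, and
$\cM=F((X_{hT})_+,P_n)$ is an $\cA$-module with $\pi_{-k}\cM=M_n^k$. Following
Greenlees and May \cite{GM}, let $\Gamma\cM$ be the smash product over $\cA$ of
$\cM$ with the fibres of the $N$ maps $\cA\to\cA[t_i^{-1}]$. It has a finite
filtration, giving a spectral sequence
$$E_2^{s,k}=H^s_I(M_n)^k\Longrightarrow\pi_{-s-k}\Gamma\cM\,,\qquad
d_r\colon E_r^{s,k}\to E_r^{s+r,k-r+1}\,,$$
concentrated in the range $0\leqslant s\leqslant N$.

The fibre of $\cA\to\cA[t_i^{-1}]$ is a sequential colimit of iterated
extensions of the modules $\Sigma^{2a-1}\cA/t_i$ with $a\geqslant1$. So
$\Gamma\cM$ is built, by extensions and sequential colimits, from non-negative
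suspensions of $\cM/(t_1,\ldots,t_N)$. Taking the cofibre of an Euler class
amounts to passing to the corresponding circle bundle, and
$(X\times T)_{hT}\simeq X$. Hence
$$\cM/(t_1,\ldots,t_N)\simeq F(X_+,P_n)\,.$$
Since $P_n^k(X)=0$ for $k>d$, it follows that $\pi_{-k}\Gamma\cM=0$ for $k>d$.

Now let $k>\max(d,b+N)$. No differential enters $E_r^{0,k}$. A differential
leaving it has target $E_r^{r,k-r+1}$ with $r\geqslant2$. This is zero if
$r>N$, and it is zero for $r\leqslant N$ because then $k-r+1>b$. So
$E_2^{0,k}=E_\infty^{0,k}$, which is a quotient of $\pi_{-k}\Gamma\cM=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
By Lemma~\ref{lemma:serre} we may choose $b$ so that $H^s_I(M_m)$ vanishes in
degrees greater than $b$ for all $s\geqslant2$. We show, by induction on
$n\geqslant m$, that the same $b$ serves for $M_n$.

Let $n>m$. Ignoring shifts of degree in the first and last occurrences of
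$K_n$, the sequence \eqref{bockstein} breaks up into short exact sequences
\begin{gather*}
0\to K_n\to M_n\to v_nM_n\to0\,,\qquad
0\to v_nM_n\to M_n\to M_n/v_nM_n\to0\,,\\
0\to M_n/v_nM_n\to M_{n-1}\to K_n\to0\,.
\end{gather*}
As $K_n$ is bounded above, $H^s_I(K_n)=0$ for $s\geqslant1$. So for
$s\geqslant2$ the map $H^s_I(M_n)\to H^s_I(v_nM_n)$ is surjective, and the map
$H^s_I(M_n/v_nM_n)\to H^s_I(M_{n-1})$ is injective. The middle sequence
therefore yields an exact sequence
$$H^s_I(M_n)^{k+2(p^n-1)}\xrightarrow{v_n}H^s_I(M_n)^k\lra H^s_I(M_{n-1})^k\,.$$
For $k>b$ the last group is zero by induction. Every element of $H^s_I(M_n)$ of
degree greater than $b$ is thus $v_n$ times an element of strictly larger
degree. Since $H^s_I(M_n)$ is bounded above by Lemma~\ref{lemma:serre}, it
vanishes in degrees greater than $b$. This completes the induction.

Finally, $K_n$ is contained in $H^0_I(M_n)$ for $n\geqslant m$, so by
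Lemma~\ref{lemma:ss} we may take $b'=\max(d,b+N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:height}]
Suppose first that $G$ is a torus $T$. We argue by induction on the number of
equivariant cells of $X$, for all tori at once. The empty complex has height
zero.

Let $Z$ be the kernel of the action and $Z_0$ its identity component. Then
$T\cong Z_0\times T/Z_0$, so $X_{hT}\simeq BZ_0\times X_{h(T/Z_0)}$. Taking the
product with $\CP$ adjoins a power series variable and does not alter the
height. The finite group $Z/Z_0$ can be divided out one cyclic subgroup at a
time, using Proposition~\ref{prop:kernel}. As $X$ has the same cells when
regarded as a $T/Z$-complex, we may assume that $T$ acts faithfully.

For each of the finitely many subgroups $C$ of order $p$, the subcomplex $X^C$
now has fewer cells than $X$. By induction there is an $m\geqslant1$ with
$h((X^C)_{hT})\leqslant m$ for all such $C$. By
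Proposition~\ref{prop:localise}, $K_n(X_{hT})$ is bounded above for each
$n\geqslant m$. By Proposition~\ref{prop:uniform}, these modules all vanish in
degrees greater than a fixed $b'$. By Corollary~\ref{cor:lower}, $K_n(X_{hT})$
also vanishes in degrees up to $2p^n$. Hence it is zero whenever $n\geqslant m$
and $2p^n\geqslant b'$, and $h(X_{hT})$ is finite.

For general $G$, choose an embedding in some $U(N)$, with maximal torus $T$,
and put $X'=U(N)\times_GX$. This is a finite $U(N)$-CW complex, and so has the
$T$-homotopy type of a finite $T$-CW complex \cite{Illman}. The projection
$$X'_{hT}\lra X'_{hU(N)}\simeq X_{hG}$$
is the flag bundle of a complex vector bundle of rank $N$. By the projective
bundle theorem it embeds $P_n^*(X_{hG})$ in $P_n^*(X'_{hT})$. Thus
$h(X_{hG})\leqslant h(X'_{hT})$, which is finite.
\end{proof}

\begin{remark}\label{remark:flag}
More precisely, the projective bundle theorem shows that $P_n^*(X'_{hT})$ is,
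as an $R_n$-module, a direct sum of $N!$ shifted copies of $P_n^*(X_{hG})$. As
$A_n$ is finite over $R_n$, Lemma~\ref{lemma:noeth} shows that $P_n^*(X_{hG})$
is a finitely generated $R_n$-module.
\end{remark}

\section{Finite generation of $BP^*(X_{hG})$}
\label{section:limit}
We now pass to the top of the tower, proving Theorem~\ref{theorem:main} and the
first four parts of Theorem~\ref{theorem:basics}. Put
$$R=BP^*(BU(N))=\lim_nR_n\,,$$
all limits being taken degreewise.

\begin{defn}
A \emph{regular tower} is a sequence of finitely generated $R_n$-modules $L_n$,
for $n\geqslant m$, with $R_n$-linear maps $L_n\to L_{n-1}$ such that
$$0\to L_n\xrightarrow{v_n}L_n\to L_{n-1}\to0$$
is exact for every $n>m$.
\end{defn}

\begin{lemma}\label{lemma:tower}
The limit $L$ of a regular tower has a finite resolution by finitely generated
free $R$-modules.
\end{lemma}

\begin{proof}
The maximal homogeneous ideal of $R_m$ is generated by a regular sequence, so
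$L_m$ has finite projective dimension. We use induction on this dimension.

Choose a minimal set of homogeneous generators of $L_m$ and lift them to $L$,
as we may because the maps in the tower are surjective. Let $F_n$ and
$F_\infty$ be the free modules on these generators over $R_n$ and over $R$.
Since $L_n/(v_{m+1},\ldots,v_n)L_n=L_m$, each map $F_n\to L_n$ is surjective by
Nakayama's lemma. By the snake lemma the kernels $L_n'$ form a regular tower.
In particular $\lim^1L_n'=0$, and we have an exact sequence
$$0\lra\lim_nL_n'\lra F_\infty\lra L\lra0\,.$$
If $L_m$ is projective, then $L_m'=0$ by minimality. Nakayama's lemma then gives
$L_n'=0$ for all $n$, and $L$ is free. Otherwise $L_m'$ has smaller projective
dimension than $L_m$, and the inductive hypothesis applies to $\lim L_n'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Put $Y=X_{hG}$ and $m=h(Y)$, which is finite by Theorem~\ref{theorem:height}.
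By \eqref{bockstein} and Remark~\ref{remark:flag}, the modules $P_n^*(Y)$ for
$n\geqslant m$ form a regular tower. The connectivity of $BP\to P_n$ tends to
infinity with $n$, so $BP$ is the homotopy limit of the $P_n$. The $\lim^1$
term in the Milnor sequence vanishes, the maps in the tower being surjective.
Thus
\begin{equation}\label{limit}
BP^*(Y)=\lim_nP_n^*(Y)\,,
\end{equation}
and Lemma~\ref{lemma:tower} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:basics}, parts {\em (1)} to {\em (4)}]
We keep the notation $Y=X_{hG}$ and $m=h(Y)$.

\smallskip\noindent
(1) By \eqref{limit}, the map $BP^*(Y)\to P_n^*(Y)$ is surjective for
$n\geqslant m-1$. By \eqref{bockstein}, $h(Y)$ is the least $m$ with this
property. For $j\geqslant n\geqslant m$, the sequence $v_j,v_{j-1},\ldots,v_m$
is regular on the finitely generated $R_j$-module $P_j^*(Y)$. Regular sequences
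on such a module may be permuted, so $v_n$ is injective on $P_j^*(Y)$. It is
therefore injective on the limit \eqref{limit}.

\smallskip\noindent
(2) Recall that Quillen's ring map $BP\to MU_{(p)}$ extends to an equivalence
of $BP$-module spectra $\prod_\alpha\Sigma^{|x^\alpha|}BP\to MU_{(p)}$, where
the $x^\alpha$ are the monomials in a set of polynomial generators for
$\pi_*MU_{(p)}$ over $\pi_*BP$. So, naturally in $Y$, each element of
$MU_{(p)}^*(Y)$ is uniquely a formal sum $\sum x^\alpha y_\alpha$ with
$y_\alpha\in BP^*(Y)$, and $BP^*(Y)$ acts on such sums termwise. Let
$z_1,\ldots,z_k$ generate $BP^*(Y)$ over $R$, and write
$y_\alpha=\sum_ir_{\alpha i}z_i$. Then
$$\sum_\alpha x^\alpha y_\alpha
=\sum_i\Bigl(\sum_\alpha x^\alpha r_{\alpha i}\Bigr)z_i\,,$$
so the $z_i$ generate $MU_{(p)}^*(Y)$ over $MU_{(p)}^*(BU(N))$.

\smallskip\noindent
(3) Let $G$ be finite. The suspension spectrum of $BG$ is the wedge of its
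localisations at the primes dividing $|G|$. So the reduced cobordism of $BG$ is
the product, over these primes, of the reduced groups
$J_p=\widetilde{MU}{}_{(p)}^*(BG)$. It suffices to show that each $J_p$ is
finitely generated over $MU^*\pow{c_1,\ldots,c_N}$.

Take a model of $BG$ with finite skeleta. The inclusion of each skeleton in the
next is zero on reduced rational cohomology, so it has finite image on reduced
cobordism in each degree. Hence $J_p$ is, in each degree, a profinite group in
the skeletal topology.

Let $z_1,\ldots,z_k$ be generators as in (2), and let $\varepsilon$ denote
restriction to the base point. The elements $z_i-\varepsilon(z_i)$, together
with the images of the $c_j$ in $J_p$, generate $J_p$ over
$MU_{(p)}^*\pow{c_1,\ldots,c_N}$. Call these generators $y_1,\ldots,y_l$. They
generate
$$Q=J_p\Big/\sum_jc_jJ_p$$
over $MU_{(p)}^*$, so $Q$ is countable. In each degree $\sum c_jJ_p$ is the
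continuous image of a compact group, and so is closed. Thus $Q$ is in each
degree a countable profinite group, and therefore finite. Every subgroup of a
finite $\Z_{(p)}$-module is a submodule, so the $y_i$ already generate $Q$ over
$MU^*$.

Any $x\in J_p$ can now be written as $\sum a_iy_i+\sum c_jx_j$ with
$a_i\in MU^*$ and $x_j\in J_p$. Repeat this with the $x_j$. After $r$ steps the
remainder is a sum of multiples of $r$-fold products of Chern classes, and so
vanishes on the $(2r-1)$-skeleton. In the limit $x$ is expressed as a linear
combination of the $y_i$ over $MU^*\pow{c_1,\ldots,c_N}$.

\smallskip\noindent
(4) The kernel of $R\to\Z_{(p)}[c_1,\ldots,c_N]$ is the closure of the ideal
generated by $BP^{<0}$, and so acts trivially on
$BP^*(BG)\ctensor_{BP^*}\Z_{(p)}$. By Theorem~\ref{theorem:main} this ring is
therefore a finite module over $\Z_{(p)}[c_1,\ldots,c_N]$. The integral
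statement follows in the same way from (3).
\end{proof}

\section{Examples}
\label{section:examples}
We end by comparing the height of a finite group with its $p$-rank, the point
at which the tower of varieties in \cite{GHS} becomes constant. The following
is part (5) of Theorem~\ref{theorem:basics}.

\begin{prop}\label{prop:rank}
Let $G$ be a finite group of $p$-rank $r$. Then $h(BG)\geqslant r$, with
equality if the Sylow $p$-subgroups of $G$ are abelian.
\end{prop}

\begin{proof}
First let $H$ be a product of $k$ cyclic $p$-groups, embedded in a torus $T$.
The Borel construction of $T/H$ is $BH$ for the action of $T$, and is
contractible for the action of $T/H$. A point has height zero, so $k$
applications of Proposition~\ref{prop:kernel} give $h(BH)\leqslant k$. If $S$
is a Sylow $p$-subgroup of $G$, then $P_n^*(BG)$ embeds in $P_n^*(BS)$ by
transfer. Hence $h(BG)\leqslant r$ when $S$ is abelian.

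For the lower bound, write $\dim$ for the Krull dimension of a module after
localisation at the maximal homogeneous ideal. Put $m=h(BG)$ and fix
$n\geqslant\max(m,r)$. Let $H$ be as above, with $k\leqslant r$. By
\eqref{gysin}, $P_n^*(BH)$ is obtained from $P_n^*$ by repeatedly adjoining a
power series variable and dividing by a non-zero-divisor in the maximal ideal.
So $\dim P_n^*(BH)=n+1$. The same then holds for every abelian subgroup of $G$,
as its $p'$-part does not affect $P_n$-cohomology.

Now embed $G$ in $U(N)$, with maximal torus $T$. The isotropy groups of $T$ on
$U(N)/G$ are isomorphic to abelian subgroups of $G$. Induction on the cells,
together with Remark~\ref{remark:flag}, gives $\dim P_n^*(BG)\leqslant n+1$.
The sequence $v_n,\ldots,v_m$ is regular on $P_n^*(BG)$, with quotient
$P_{m-1}^*(BG)$, whence
$$\dim P_{m-1}^*(BG)\leqslant(n+1)-(n-m+1)=m\,.$$
Finally, \eqref{bockstein} exhibits each $P_{j-1}^*(BG)$ as an extension of a
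submodule of $P_j^*(BG)$ by a quotient of it. Dimension therefore does not
increase as we descend the tower, and $\dim H^*(BG;\F)\leqslant m$. By
Quillen's theorem \cite{Quillen} this dimension is $r$.
\end{proof}

\begin{example}
Take $p=2$ and $G=A_4$. The Sylow subgroup is abelian of rank two, so
$h(BA_4)=2$. Every class in $\BPn[1]^*(BA_4)$ therefore lifts to $BP^*(BA_4)$,
whereas some class in $H^*(BA_4;\Z_{(2)})$ does not. More generally,
Proposition~\ref{prop:rank} shows that no bound in
Theorem~\ref{theorem:height} can be uniform in $G$.
\end{example}

\begin{example}
Let $\Gamma$ be a discrete group which has a torsion free normal subgroup
$\Gamma'$ of finite index, and which acts properly and cocompactly on a
contractible $\Gamma$-CW complex $E$. Then $X=E/\Gamma'$ is a finite complex
for the finite group $G=\Gamma/\Gamma'$, and $X_{hG}\simeq B\Gamma$. So
$BP^*(B\Gamma)$ has a finite free resolution over the power series ring on the
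Chern classes of any faithful representation of $G$. This applies in particular
to arithmetic groups and to mapping class groups of closed surfaces.
\end{example}

\begin{remark}
For a general finite group we have proved only that
$r\leqslant h(BG)<\infty$, and we do not claim that $h(BG)$ is determined by
$r$. The integer $b$ in the proof of Proposition~\ref{prop:uniform} comes from
a Noetherian argument, and it is this which prevents us from giving an explicit
upper bound.
\end{remark}

\end{document}
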